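# The Kutasov–Schwimmer and Brodie index identities at finite rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kutasov–Schwimmer duality (one adjoint field) and Brodie duality (two adjoint fields) predict transformations between elliptic hypergeometric integrals of different dimensions. We prove the Kutasov–Schwimmer identity at all ranks, and the Brodie identity of type $D_{k+2}$ for all odd $k$. For even $k$ the Brodie identity is false at every rank, except in one self-dual case where it is a tautology. It becomes true if the weight of the second adjoint changes sign.

## 1. Results

For $0<|p|,|q|<1$ put $\kappa=(p;p)_\infty(q;q)_\infty$ and
$$\Gamma(u)=\prod_{i,j\ge0}\frac{1-p^{i+1}q^{j+1}/u}{1-p^iq^ju},\qquad \theta(u)=\theta_p(u)=(u;p)_\infty(p/u;p)_\infty .$$
We use the relations $\Gamma(u)\Gamma(pq/u)=1$, $\Gamma(\pm\sqrt{pq})=1$, $\Gamma(qu)=\theta(u)\Gamma(u)$, $\theta(p/u)=\theta(u)$ and $\theta(pu)=-\theta(u)/u$. Also $\kappa(1-u)\Gamma(u)\to1$ as $u\to1$. We write $\Pi z$ for the product of the entries of a list $z$, and $\mathbb N=\{0,1,\dots\}$.

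We treat two cases together. All adjoint weights have modulus less than 1.

- **Type A:** one adjoint weight $x$. Put $h=x^2$.
- **Type D:** two adjoint weights $x,y$ with $xy^2=pq$. Put $h=x$.

With $c$ running over the adjoint weights, define
$$W(z)=\kappa^N\,\frac{\prod_c\prod_{i,j=1}^N\Gamma(cz_i/z_j)}{\prod_{i\ne j}\Gamma(z_i/z_j)}\prod_{i=1}^N\prod_{f=1}^F\Gamma(s_f/z_i)\Gamma(t_fz_i),$$
$$I_N(s,t;B)=\frac1{N!}\oint_{\Pi z=B}W(z)\prod_{i<N}\frac{dz_i}{2\pi iz_i}.$$
The contour is the unit torus when $|s_f|,|t_f|<1=|B|$. Elsewhere $I_N$ is defined by analytic continuation (§2). Up to the rank-independent factor $\kappa\prod_c\Gamma(c)$, this is the supersymmetric index of $SU(N)$ gauge theory with these adjoints, $F$ flavours and baryon fugacity $B$. The parameters are *balanced* if
$$\prod_f s_ft_f=(pq)^Fh^{-N}.\tag{1}$$

Fix $k\ge1$. The *duality locus* is $x^{k+1}=pq$; in type D this means $y^2=x^k$. On it define a list $M$ and a number $\mu$:
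$$\text{A: } M=(x^i)_{0\le i<k},\ \ \mu=x^{k-1};\qquad \text{D: } M=(x^iy^j)_{0\le i<k,\ 0\le j\le2},\ \ \mu=x^{2k-1}.$$
Put
$$N'=|M|F-N,\quad s'_f=\frac1{s_f},\quad t_f'=\frac{pq}{\mu t_f},\quad \gamma=\frac{\mu^{N'}}{(\Pi M)^F(\Pi s)^{|M|}},\quad \mathcal M=\prod_{u\in M}\prod_{f,f'}\Gamma(us_ft_{f'}).$$
The primed parameters are again balanced, and priming is an involution that inverts $\gamma$ and $\mathcal M$. The dualities of Kutasov–Schwimmer [1] (type A) and Brodie [2] (type D) predict, for balanced parameters,
$$I_N(s,t;B)=\mathcal M\;I_{N'}(s',t';\gamma B).\tag{2}$$
The customary normalization follows from $I_N(\lambda s,t/\lambda;\lambda^NB)=I_N(s,t;B)$. We call the two sides of (2) electric and magnetic.

**Theorem 1.** Let $k\ge1$, $F\ge2$ and $1\le N<|M|F$.

**(a)** In type A, (2) holds.

**(b)** In type D, (2) holds for odd $k$. It also holds for even $k$ if $y=-x^{k/2}$.

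**(c)** In type D with $k$ even and $y=x^{k/2}$, which is the conjectured case, (2) is false unless $(F,N)=(2,3k)$.

For $(F,N)=(2,|M|)$ one has $\mathcal M=1$, and rescaling by $\lambda=s_1s_2$ makes (2) a tautology. We exclude $F=1$ because (1) then forces $s_1t_1$ to be a power of $x$, which pinches a contour except in a trivial case.

**Previous results.** Type A with $k=1$ is Rains's $A_n$ transformation [3]. Dolan and Osborn [4] identified it with Seiberg duality and matched the type A indices in the large-rank limit. Spiridonov and Vartanov [5, §9] stated both types as finite-rank conjectures. Kutasov and Lin [6] matched type D in the large-rank limit for both parities of $k$. Benvenuti, Comi, Pasquetti and Sacchi [7] derived the symplectic and three-dimensional analogues of type A.

For $k\ge2$, the best finite-rank result on (2) that I know is that of Huang, Ren and Wang [8]. They prove type A for $(F,N)=(2,k+1)$, and on the locus $p=q^k$. I know of no finite-rank result in type D with $k\ge2$. Intriligator and Nardoni [9] gave physical arguments against the duality for even $k$.

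**Method.** The plan comes from Schlosser's proof of an $A_{r-1}$ ${}_8\psi_8$ summation [10]. He combines a partial fraction decomposition with Ismail's principle [11] that a bilateral identity can be recovered from a discrete set of parameter values at which it truncates. We apply this to $B$, with residues in place of values. The bilateral Laurent series of $I_N$ is determined by its partial fraction expansion (§2). The residues are finite elliptic hypergeometric sums (§4), which we compare by another partial fraction argument (§3).

Residues in baryon fugacities and vortex factorization are familiar in physics [12–15], and so is the link between duality and vortex wall-crossing [16]. We prove the versions we need.

## 2. The index is determined by its poles

Let $\Lambda^+$ be the monoid, and $\Lambda$ the group, generated by $p$, $q$ and the adjoint weights. Put $\mathcal S=\bigcup_fs_f\Lambda^+$, and assume that no $1/t_f$ lies in $\mathcal S$. "Generic flavours" includes the conditions $s_ft_{f'}\notin\Lambda$ and, for $f\neq f'$, $s_f/s_{f'}\notin\Lambda$.

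### Contours

Call a bounded open set $\Omega$, bounded by finitely many circular arcs, *admissible* if

- it contains $0$ and every $s_f$;
- its closure contains no $1/t_f$;
- $c\overline\Omega\subset\Omega$ for each generator $c$ of $\Lambda^+$.

An example is the union $\Omega_r$ of a small disc $|z|<r$ and discs $|z/v-1|<\epsilon(|v|)$ about the remaining points $v\in\mathcal S$, with $\epsilon$ small and strictly decreasing. For $e\in\mathbb Z$ put
$$J_e=\frac1{N!}\oint_{(\partial\Omega)^N}W(z)(\Pi z)^e\prod_i\frac{dz_i}{2\pi iz_i}.$$

This does not depend on $\Omega$. By taking intersections it suffices to compare $\Omega'\subset\Omega$. If $c\overline\Omega\subset\Omega'$ for all generators $c$, then $W$ is holomorphic on $(\overline\Omega\setminus\Omega')^N$ and Cauchy's theorem applies. In general, interpolate by the sets $\Omega'\cup(\Omega\cap\{|z|<r_j\})$ with slowly decreasing $r_j$. Hence $J_e$ is holomorphic in the parameters.

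### Local residues

Near a point $v$ write $z_i=v_i(1+\zeta_i)$. The poles of $W$ near $\zeta=0$ lie on hyperplanes $\zeta_i=0$ and $\zeta_i=\zeta_j$. Define $\operatorname{Res}_v$ to be the iterated residue at $\zeta=0$, with respect to $\prod dz_i/z_i$, taken in order of decreasing $|v_i|$. Equivalently, integrate over small circles $|\zeta_i|=\epsilon_i$ whose radii increase in that order. Only the relative order of variables joined by a pole matters.

Consider an integral over a product of small circles, or of boundaries of thin annuli, whose relative widths increase as the modulus decreases. Integrate in order of decreasing modulus. Poles joining a variable to later variables lie outside its contour. So it picks up only fixed poles and poles joined to earlier variables, whose values are already fixed. This gives the following rule.

**(R)** *Such an integral is the sum of $\operatorname{Res}_v$ over the enclosed points. Since the contour can stay fixed while the parameters move slightly, the sum of $\operatorname{Res}_v$ over a cluster of merging points is holomorphic in the parameters.*

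For $W$, only points of $\mathcal S^N$ contribute.

### Continuation in $B$

In the initial domain, $I_N=I^++I^-$, where $I^+=\sum_{e\ge0}J_eB^{-e}$ and $I^-=\sum_{e<0}J_eB^{-e}$. For large $|B|$, the function $I^+$ is the integral above with $B/(B-\Pi z)$ in place of $(\Pi z)^e$.

Taking $\Omega=\Omega_r$ with $r$ arbitrarily small continues $I^+$ in all variables. The result is meromorphic in $B\in\mathbb C^*$, with poles only at products of $N$ points of $\mathcal S$, and
$$\operatorname*{res}_{B=B_0}I^+\,\frac{dB}B=\frac1{N!}\sum_{v\in\mathcal S^N,\ \Pi v=B_0}\operatorname{Res}_vW.\tag3$$
The symmetry $z\mapsto1/z$, $s\leftrightarrow t$ continues $I^-$ in the same way. Thus (2) follows if
$$J_e=\mathcal M\gamma^{-e}J'_e\qquad\text{for all }e\in\mathbb Z.\tag4$$

**Lemma 2.** Let $0<\rho<1$ and assume (1). Suppose that $p$, $q$, the adjoint weights and the $s_f$ have moduli in $\rho^{\mathbb Z}$, and that no $t_f$ does. Then $J_e=\sum_lJ_{e,l}$, with absolute convergence, where
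$$J_{e,l}=\frac1{N!}\sum_{v\in\mathcal S^N,\ |\Pi v|=\rho^l}\operatorname{Res}_v\big(W\cdot(\Pi z)^e\big).$$

*Proof.* Choose $n_0$ with all $|s_f|\le\rho^{n_0}$. Put $\epsilon_n=\epsilon\,(1-1/(n-n_0+2))$ with $\epsilon$ small. For large $n_1$, an admissible set is formed by the annuli $|\log_\rho|z|-n|<\epsilon_n$, $n_0\le n\le n_1$, and the disc $|z|<\rho^{n_1+1/2}$.

Consider a component torus of the contour whose smallest circle has index $n$. Every gamma function in the numerator of $W$ is evaluated at logarithmic distance at least a constant times $n^{-2}$ from its poles. Put $\omega_1=-\log|p|$, $\omega_2=-\log|q|$ and $\xi=\log|u|=O(n)$. For such arguments
$$\log|\Gamma(u)|\le-\frac{(\xi+(\omega_1+\omega_2)/2)^3}{6\omega_1\omega_2}+O(n\log n).$$
Indeed, for $\xi>0$, replacing each $\log|1-up^iq^j|$ by $\max(\xi-i\omega_1-j\omega_2,0)$ costs $O(n\log n)$ in total. The midpoint rule evaluates the resulting sum with error $O(n)$. For $\xi<0$, bound the numerator of $\Gamma$ in the same way. Consequently
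$$\log|\Gamma(cu)\Gamma(c'/u)|\le-\frac{\log|cc'/pq|}{2\omega_1\omega_2}\,\xi^2+O(n\log n).$$
The factor $1/(\Gamma(u)\Gamma(1/u))=\theta_p(u)\theta_q(1/u)$ contributes at most $(\omega_1+\omega_2)\xi^2/(2\omega_1\omega_2)+O(n)$.

Adding these bounds and using (1), we get, with $\xi_i=\log|z_i|$,
$$\log|W|\le\frac{\log|h|}{2\omega_1\omega_2}\Big(N\sum_i\xi_i^2-\sum_{i<j}(\xi_i-\xi_j)^2\Big)+O(n\log n).$$
The bracket equals $(\sum\xi_i)^2$. The $\xi_i$ are bounded above and $|h|<1$, so $W=O(\exp(-\delta n^2))$ for some $\delta>0$. There are $O(n^{N-1})$ such tori. Let $n_1\to\infty$ and apply (R). ∎

## 3. A finite transformation

A *character* is a finite formal sum $E=\sum n_uu$ of monomials with integer coefficients. Put
$$E^*=\sum n_uu^{-1},\qquad \theta[E]=\prod\theta(u)^{n_u},\qquad \Gamma[E]=\prod\Gamma(u)^{n_u}.$$
We identify a list with the sum of its entries. Let $Y=0$ in type A and $Y=y$ in type D. Put
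$$q_1=1/q,\qquad q_2=x,\qquad g=p/(q_1q_2),$$
so that $g=y^2$ in type D.

Take $Q=(Q_1,\dots,Q_r)$ and $U=(U_1,\dots,U_{\nu r})$, where $\nu=2$ in type A and $\nu=1$ in type D. A partition $\lambda$ has rows $\lambda_0\ge\lambda_1\ge\cdots$, columns $\tilde\lambda_0\ge\tilde\lambda_1\ge\cdots$, and boxes $(i,j)$ with $0\le i<\lambda_j$. For a tuple $(\lambda^1,\dots,\lambda^r)$ set
$$K=\sum_\alpha Q_\alpha\sum_{(i,j)\in\lambda^\alpha}q_1^iq_2^j,\qquad \mathcal H=QK^*-(1-q_1)KK^*,\qquad \mathcal T=\mathcal H+q_1q_2\mathcal H^*.$$
The standard arm–leg formula [17, Theorem 2.11] states that
$$\mathcal T=\mathcal N+q_1q_2\mathcal N^*,\qquad \mathcal N=\sum_{\alpha,\beta}\frac{Q_\alpha}{Q_\beta}\sum_{(i,j)\in\lambda^\alpha}q_1^{\lambda^\alpha_j-i}q_2^{\,j+1-\tilde\lambda^\beta_i}.\tag5$$
Summing over tuples with $n$ boxes, define
$$Z_n(Q;U)=\sum\frac{\theta[UK^*]\,\theta[Y\mathcal H]}{\theta[\mathcal T]}.$$
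This is invariant under a common rescaling of $Q$ and $U$.

In type D we have $\theta(yu)=\theta(yq_1q_2/u)$, so
$$\theta[y\mathcal H]^2=\theta[y\mathcal T].\tag6$$
By (5), $\mathcal T$ has nonnegative coefficients. Hence $\theta[y\mathcal H]$ is holomorphic.

**Proposition 3.** Let $r\ge2$. Assume $\Pi U=g^r(\Pi Q)^2$ in type A, and $\Pi U=y^r\,\Pi Q$ in type D. Then, with entrywise division,
$$Z_n(Q;U)=Z_n(q_1q_2/Q;\ p/U).$$

In type A this is an elliptic form of the wall-crossing formulas of [18, 19]. The proof uses the iterated residues of [20] and a recursion of Zamolodchikov type (compare [21]).

*Proof.* Both sides are meromorphic in all parameters, so we may take $q_1,q_2$ generic with $|q_1|,|q_2|<1$. We use induction on $n$; the case $n=0$ is trivial.

*Step 1: both sides are residue sums of one function.* Introduce extra parameters $P_1,\dots,P_r$. Put $E=(1-q_1)(1-q_2-Y)$ and
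$$\varphi(w)=\frac{\theta[(U+YQ)/w]}{\theta[Q/w]\,\theta[wP^*]},\qquad \Phi_n=\big((p;p)_\infty^2\,\theta[E-1]\big)^n\prod_{i=1}^n\varphi(w_i)\prod_{i\ne j}\theta[Ew_i/w_j].$$
Let $Z_n^-[\varphi]=\frac1{n!}\sum_v\operatorname{Res}_v\Phi_n$, where the coordinates of $v$ range over the quadrants $Q_\alpha q_1^{\mathbb N}q_2^{\mathbb N}$. Define $Z_n^+[\varphi]$ in the same way in the variables $1/w_i$, with $w_i$ in the quadrants $P_\alpha q_1^{-\mathbb N}q_2^{-\mathbb N}$.

Let $P,Q$ be generic. Suppose that the residues taken so far are at the boxes of a tuple with character $K$. In the next variable $w$, the only factor that can have a relevant pole is
$$1\big/\theta\big[(Q-(1-q_1)(1-q_2)K)/w\big].$$
The character $Q-(1-q_1)(1-q_2)K$ is the sum of the addable boxes minus $q_1q_2$ times the sum of the removable boxes. So the poles are simple and lie at addable boxes.

Therefore $Z_n^-$ is the sum, over tuples, of $\Phi_n(K)$ with every $\theta(1)$ replaced by $(p;p)_\infty^2$. When $P=Q/(q_1q_2)$, this is the left side of the proposition. Using $\theta(u)=\theta(p/u)$, we see that $Z_n^+$ is then the right side.

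*Step 2: quasi-periodicity.* Let $P=Q/(q_1q_2)$. The hypothesis on $\Pi U$ makes $\Phi_n$ invariant under each $w_i\mapsto pw_i$. The substitution $(Q_\alpha,U_1)\mapsto(pQ_\alpha,p^\nu U_1)$ multiplies $\varphi$ by a constant times $(Q_\alpha/U_1)^\nu$. It therefore multiplies both $Z_n^\pm$ by the $n$th power of this factor.

*Step 3: the difference has no poles.* By (5) and (6), poles can occur only where some $Q_\beta/Q_\alpha$, $\alpha\neq\beta$, lies in $\langle q_1,q_2,p\rangle$. By Step 2 and symmetry, it suffices to consider a generic point of a divisor $Q_2=Q_1q_1^aq_2^b$.

If no $P_\beta$ lies in a $Q$-quadrant, then (R) shows that $Z_n^\pm$ are holomorphic there. Up to exchanging $Q_1$ and $Q_2$, this leaves the case $a,b\ge1$. Put
$$R=Q_1\sum_{0\le i<a,\ 0\le j<b}q_1^iq_2^j,\qquad \delta=Q_1q_1^{a-1}q_2^{b-1}/P_2.$$

Let $P$ vary independently near our point. The function $\theta(\delta)Z^-_n$ can have poles only on $Q_2=Q_1q_1^aq_2^b$. By (R) it has none there when $\delta\ne1$. So it is holomorphic near the point.

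On $\delta=1$, with $Q_2$ generic, only tuples containing the rectangle $R$ contribute. Their sum is $c_RZ^-_{n-ab}[\tilde\varphi]$, where
$$\tilde\varphi(w)=\varphi(w)\,\theta[E(wR^*+R/w)].$$
Here $c_R$ is $\Phi_{ab}(R)$, regularized as in Step 1 and with the factor $1/\theta(\delta)$ omitted. The residue sum for $\tilde\varphi$ is over the quadrants at $Q_1q_1^a,Q_1q_2^b,Q_2,\dots,Q_r$. To verify this, run Step 1 starting from $K=R$. The additional possible poles $u/q_1,u/q_2$, for $u\in R$, lie outside these quadrants.

Now return to the original point, using (R). There
$$(1-q_1)(1-q_2)R=Q_1+Q_2-Q_1q_1^a-Q_1q_2^b.$$
Also, by $\theta(u)=\theta(p/u)$,
$$\theta[-Y(1-q_1)(wR^*+R/w)]=\theta[-Y(1-q_1)(1-q_2)R/w].$$
Hence $\tilde\varphi$ is the function $\varphi$ for the parameters
$$\tilde Q=(Q_1q_1^a,\ Q_1q_2^b,\ Q_3,\dots,Q_r),\qquad \tilde P=\tilde Q/(q_1q_2).$$

The rectangle $R$ is also the $a\times b$ rectangle grown from $P_2$. The same argument therefore gives $\theta(\delta)Z_n^+=c_RZ^+_{n-ab}[\tilde\varphi]$ at our point, with the same $c_R$. We have $\Pi\tilde Q=\Pi Q$, and no $\tilde P_\beta$ lies in a $\tilde Q$-quadrant. By induction and continuity, $Z^+_{n-ab}[\tilde\varphi]=Z^-_{n-ab}[\tilde\varphi]$. So the pole cancels in $Z_n^+-Z_n^-$.

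*Step 4.* Vary $u=Q_1$ with $Q_1Q_2$ fixed and the other parameters generic. The difference $G(u)=Z_n^+-Z_n^-$ is holomorphic on $\mathbb C^*$. By Step 2 it satisfies $G(pu)=Cu^{2\nu n}G(u)$ with $C\neq0$. A nonzero such function would have $-2\nu n$ zeros in a period annulus. Hence $G=0$. ∎

## 4. The residues

In this section we work off the duality locus. Assume that $x,p,q$ are multiplicatively independent and that the flavours are balanced and generic. Put $S=\sum s_f$, $T=\sum t_f$, $[a]=(1-x^a)/(1-x)$, and
$$D=(1-x-Y)-pq(1-x-Y)^*=(1-x)(1-Y+g).$$

A *vacuum* is a character $V=\sum_fs_fv_f$ with $N$ terms, where

- $v_f=[a_f]$ with $a_f\ge0$ in type A;
- $v_f=[a_f]+y[b_f]$ with $a_f\ge b_f\ge0$ in type D. Here we put $c_f=a_f-b_f$.

Its weight is
$$\Delta(V)=\Gamma[SV^*+TV+(x+Y-1)VV^*],$$
where the monomials $1$ and $pq$ cancel in pairs.

Let $Z_n(V)=Z_n(Q;U)$, where flavour $f$ contributes these entries:

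| | entries of $Q$ | entries of $U$ |
|---|---|---|
| A | $x^{1-a_f}/s_f$ | $t_f,\ \ x/s_f$ |
| D | $x^{1-a_f}/s_f,\ \ x^{1-b_f}/(ys_f)$ | $t_f,\ \ x/(ys_f)$ |

Condition (1) is exactly the hypothesis on $\Pi U$ in Proposition 3. Let $\hat Z_n(V)$ be the same sum with $p$ and $q$ exchanged.

Every point of $\mathcal S^N$ is uniquely of the form $up^{\mathbf m}q^{\mathbf n}$ with $\mathbf m,\mathbf n\in\mathbb N^N$. Here each $u_i$ is $s_fx^d$ or, in type D, $s_fyx^d$, with $d\in\mathbb Z$.

**Proposition 4.** For such $u$, the sum
$$\sum_{|\mathbf m|=m,\ |\mathbf n|=n}\operatorname{Res}_{up^{\mathbf m}q^{\mathbf n}}\big(W\cdot(\Pi z)^e\big)$$
vanishes unless $V=\sum u_i$ is a vacuum. In that case it equals
$$\Delta(V)\,h^{mn}\,\hat Z_m(V)\,Z_n(V)\,(p^mq^n\,\Pi V)^e.\tag7$$

*Proof.* The factor $(\Pi z)^e$ is the same holomorphic function of $\zeta$ in every term, and we suppress it.

*Step 1: factorization.* For integers $i,j$,
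$$\frac{\Gamma(up^iq^j)\Gamma(u)}{\Gamma(up^i)\Gamma(uq^j)}=(-u)^{-ij}p^{-j\binom i2}q^{-i\binom j2}.$$
For $\Gamma(cu)\Gamma(c'/u)$ the corresponding ratio is therefore $(pq/cc')^{ij}$. Multiplying over the factors of $W$ and using (1) gives
$$W(zp^{\mathbf m}q^{\mathbf n})=h^{|\mathbf m||\mathbf n|}\,\frac{W(zp^{\mathbf m})\,W(zq^{\mathbf n})}{W(z)}.\tag8$$

Sum (8) over all shifts with given totals, supported on a given set of indices. *This sum vanishes on $z_i=z_j$ for distinct $i,j$ in that set.* Indeed, each $W(zq^{\mathbf n})$ vanishes there, because $1/(\Gamma(u)\Gamma(1/u))=\theta_p(u)\theta_q(1/u)$. The sum over $\mathbf n$ is symmetric in $z_i,z_j$, so it vanishes to second order. The same holds for the sum over $\mathbf m$, while $W$ vanishes to exactly second order.

*Step 2: strings.* Suppose that each variable carries a label $(f,d)$, and that a germ $G(\zeta)$ has these properties:

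- Its poles are at most simple. They lie on $\zeta_i=0$ for labels with $d=0$, and on $\zeta_i=\zeta_j$ for labels $(f,d),(f,d+1)$.
- It vanishes on $\zeta_i=\zeta_j$ when the labels are equal.

Then its iterated residue, in order of increasing $d$, is zero unless for each $f$ the labels form a *string* $d=0,1,\dots,a_f-1$, each occurring once. To see this, go through the variables in order. A variable with $d\ne0$ and no predecessor has no pole at $0$. A second variable with a given label has its simple pole cancelled by the zero coming from the first.

In type A, label $u_i=s_fx^d$ by $(f,d)$. In each shifted term, the poles between variables join $d$ to $d+1$, and the latter variable has smaller modulus. So all the residues may be taken in order of increasing $d$. Summing first and using Step 1, we find that only vacua contribute.

*Step 3: type D.* Call an index *even* if $u_i\in s_fx^{\mathbb Z}$ for some $f$, and *odd* otherwise. Write $z_i$ for even variables and $w_j$ for odd ones. The only possibly singular factor joining them is
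$$\Gamma(yz_i/w_j)\Gamma(yw_j/z_i)=\frac{\Gamma(yz_i/w_j)}{\Gamma(xyz_i/w_j)}.\tag9$$

Fix the even shifts, keep the even variables at generic points of their circles, and integrate the odd variables first. As in (R), this gives the residues at points
$$w_j\in yz_{\pi(j)}\,x^{\mathbb N}p^{\mathbb N}q^{\mathbb N},$$
where $\pi$ maps odd indices to even ones. For fixed $\pi$ this is the type A situation, with the $yz_i$ in place of the $s_f$. After summing over the odd shifts, only strings survive. The denominator of (9) supplies a zero at $w_j\in xyz_ip^{\mathbb N}q^{\mathbb N}$, which kills strings of length at least two.

The result $H$ of these integrations and sums therefore has two descriptions.

1. It is a sum of simple residues at $\zeta_j=\zeta_{\pi(j)}$, over injective $\pi$ with $u_j=yu_{\pi(j)}$. Call $j$ the *partner* of $\pi(j)$.
2. It is the same sum over all such $\pi$, injective or not. That is, each odd $\zeta_j$ is integrated over tiny circles around the points $\zeta_i$ with $u_i=u_j/y$.

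Besides simple poles on $\zeta_i=0$ for $u_i=s_f$, the function $H$ can have poles only on $\zeta_i=\zeta_{i'}$ with $u_{i'}/u_i\in\{1,x^{\pm1}\}$.

If $u_{i'}=u_i$, use one circle around both points in description 2. This shows that there is no pole.

If $u_{i'}=xu_i$, use description 1. Put $\xi=xz_i/z_{i'}$, and write the position of a partner of $i$ as $yz_i\chi_i$, with $\chi_i\in p^{\mathbb N}q^{\mathbb N}$. The singular factors are
$$\Gamma(\xi),\qquad \frac{\Gamma(\xi)}{\Gamma(\xi/\chi_{i'})},\qquad\text{or}\qquad \Gamma(\xi)\,\frac{\Gamma(\xi\chi_i/\chi_{i'})}{\Gamma(\xi/\chi_{i'})},\tag{10}$$
according as $i'$ has no partner, only $i'$ has one, or both have one. A ratio $\Gamma(u\chi)/\Gamma(u)$ with $\chi\in p^{\mathbb N}q^{\mathbb N}$ is holomorphic. So $H$ has at most the simple pole of $\Gamma(\xi)$, and terms of the middle kind have no pole.

The even residues may thus be taken in order of increasing $d$. By Step 1 and description 2, the sum of $H$ over the even shifts vanishes on $\zeta_i=\zeta_{i'}$ when $u_i=u_{i'}$. By Step 2, the even points form strings. By the middle case of (10), the points with partners form an initial segment of each string. So $V$ is a vacuum.

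*Step 4: evaluation.* Let $\xi_j$ and $\eta_j$ be the local coordinates at $s_fx^j$ and $s_fyx^j$. In type A there are no $\eta_j$. Near the vacuum,
$$W=\Delta(V)\,(1+O(\zeta))\prod_{f:\,a_f>0}\frac{\prod(\eta_{j+1}-\xi_j)}{\xi_0\prod(\xi_{j+1}-\xi_j)\prod(\eta_{j+1}-\eta_j)\prod(\eta_j-\xi_j)}.$$
Taking residues at $\eta_j=\xi_j$ and then at $\xi=0$ gives $\Delta(V)$. By (8), it remains to show that $\sum_{|\mathbf n|=n}W(zq^{\mathbf n})/W(z)$ tends to $Z_n(V)$ in this iterated limit.

We first change the order of the limit. Call the differences $\eta_j-\xi_j$ *vertical*, the differences $\eta_{j+1}-\xi_j$ *diagonal*, and the others *horizontal*. A difference remains a zero or pole of $W(zq^{\mathbf n})$ exactly when the shift of its first variable is at least that of its second. Otherwise say that it *fails*. Then $W(zq^{\mathbf n})/W(z)$ is a unit times the failing horizontals and verticals, divided by the failing diagonals.

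A failing diagonal forces a failure on each of the two paths around its square. It follows that the ratio tends to zero if anything fails, whether we set the verticals or the horizontals to zero first. If nothing fails, the ratio is holomorphic.

So we may put the even points at $s_fx^j$ and the odd points at $\sigma_fx^j$, and afterwards let $\sigma_f\to ys_f$. Only shifts that weakly increase along each string survive. For these,
$$K=\sum_i\ \sum_{0\le l<n_i}(z_iq^l)^{-1}$$
is the character of a tuple of partitions. The $Q_\alpha$ are the inverses of the last points of the strings, and the partitions have at most $a_f$, respectively $b_f$, rows.

The shift replaces $V$ by $V+(q-1)K^*$. Using $\Gamma(qu)=\theta(u)\Gamma(u)$ and $\theta(u)=\theta(p/u)$, we obtain
$$\frac{W(zq^{\mathbf n})}{W(z)}=\theta\big[(T-pqS^*-DV^*)K^*+(1-q_1)(1-q_2-Y)KK^*\big].$$
At the vacuum, $T-pqS^*-DV^*=U-(1-Y+g)Q$, and the right side is the summand of $Z_n(V)$. In type D, before the limit, the entry $x/(ys_f)$ of $U$ is $x/\sigma_f$, and there are extra factors $\theta[x(1-y)(1/s_f-y/\sigma_f)K^*]$. These tend to 1, since none of their arguments tends to a point of $p^{\mathbb Z}$.

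Finally, tuples with too many rows contribute nothing to $Z_n(V)$. The entry $x/s_f$ of $U$ enforces the bound $a_f$ in type A. The entry $x/(ys_f)$ enforces the bound $b_f$ in type D.

For the remaining bound in type D, let $\lambda^\alpha,\lambda^\beta$ belong to the even and odd strings of flavour $f$, so that $Q_\beta/Q_\alpha=x^{c_f}/y$. Suppose $\tilde\lambda_0^\alpha>\tilde\lambda_0^\beta+c_f$. By (5), the box $(0,\tilde\lambda^\beta_0+c_f)$ of $\lambda^\alpha$ puts the monomial $1/y$ into $\mathcal T$. By (6), the summand vanishes. ∎

We also need $\Delta(V)$ explicitly. Put $X(v,w)=w^*-pqv-Dvw^*$. Reflection gives
$$\Delta(V)=\Gamma[TV]\prod_f\Delta_0(v_f)\prod_{f<f'}\Gamma\Big[\frac{s_f}{s_{f'}}X(v_f,v_{f'})\Big],\tag{11}$$
where $\Delta_0(v)=\Gamma[v^*+(x+Y-1)vv^*]$. With $G_a=\prod_{i=1}^a\Gamma(x^i)$,
$$\text{A: }\ \Delta_0=G_a;\qquad \text{D: }\ \Delta_0=G_b\,G_c\prod_{i=c+1}^{b+c}\Gamma(x^i/y)\prod_{i=1}^c\Gamma(yx^{1-i}).\tag{12}$$
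Type A is immediate. For type D, note that $\Gamma[E]$ depends only on $E-pqE^*$. Put $A_1=x^a$ and $A_2=yx^b$. For the characters on both sides, direct expansion gives
$$\frac{1-x}{x}(E-pqE^*)=(1-y+y^2)\Big(2+\frac{A_1}{A_2}+\frac{A_2}{A_1}\Big)-\frac{A_1+A_2}y-\frac{y^3}{A_1}-\frac{y^3}{A_2}.$$

## 5. Proof of Theorem 1(a) and (b)

The balanced duality locus is a connected open subset of an algebraic torus, once the sign of $y$ is fixed for even $k$. By the identity theorem, it suffices to prove (4) for one choice of moduli and generic phases. Choose moduli as in Lemma 2, which is possible because $F\ge2$. Then $p$ and $q$ are multiplicatively independent. In case (b) we also have
$$y\notin\langle x,p,q\rangle,\tag{13}$$
since this group is freely generated by $x$ and $p$, and $y^2=x^k$.

Approach this point through parameters as in §4. By (R), $J_{e,l}$ is the limit of a finite sum of terms (7). The factor $1/N!$ cancels the orderings of each vacuum.

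Each of these terms is continuous at our point. For $\Delta(V)$ this follows from (11)–(13). For $Z_n(V)$, we check that no monomial of $\mathcal T$ lies in $p^{\mathbb Z}$. By (5), those with $\alpha=\beta$ are $(q^ix^j)^{\pm1}$ with $i,j\ge0$ not both zero, and these are not powers of $p$. The others are excluded by genericity of the flavours and by (13). The same applies to $\hat Z_m(V)$.

Since $\Gamma(x^{k+1})=0$, the weight vanishes unless every $a_f\le k$ in type A, or every $b_f,c_f\le k$ in type D. The surviving electric and magnetic vacua correspond bijectively under
$$v_f'=\mu(M-v_f)^*,\qquad V'=\mu(MS-V)^*.$$
Explicitly, $a'=k-a$ in type A, and $(b',c')=(k-b,k-c)$ in type D. Clearly $\Pi V'=\gamma\,\Pi V$. We compare the other factors of (7) and (11).

**The factor $\Gamma[TV]$.** We have $T'V'=pq\,(T(MS-V))^*$. Hence $\Gamma[TV]=\mathcal M\,\Gamma[T'V']$.

**Single flavours.** Reflection gives $G_a=G_{k-a}$, which settles type A. In type D put $\tilde G_a=\prod_{i=1}^a\Gamma(x^i/y)$. Reflection gives $\tilde G_a=\tilde G_{2k-a}$ and $\Gamma(yx^{1-i})=1/\Gamma(x^{k+i}/y)$. Therefore
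$$\Delta_0=\frac{G_bG_c\,\tilde G_{b+c}\,\tilde G_k}{\tilde G_c\,\tilde G_{k-c}},$$
which is invariant under $(b,c)\mapsto(k-b,k-c)$.

**Pairs of flavours.** In both types $DM=1-pq\mu$ and $M=\mu M^*$. Substitution gives $X(w',v')=X(v,w)$. Since $s'_{f'}/s'_f=s_f/s_{f'}$, the pair factors in (11) agree.

**The finite sums.** By the table in §4, the magnetic parameters are $Q'_\alpha=x/(\mu Q_\alpha)$ and $U'_j=pq/(\mu U_j)$. Rescaling by $\mu/q$ turns them into $q_1q_2/Q_\alpha$ and $p/U_j$. Proposition 3 gives $Z_n(V')=Z_n(V)$, and likewise $\hat Z_m(V')=\hat Z_m(V)$.

Thus each electric term (7) is $\mathcal M\gamma^{-e}$ times the corresponding magnetic term. Lemma 2 gives (4), and hence (2). ∎

## 6. Proof of Theorem 1(c)

Put $k=2\ell$, $y=x^\ell$ and $L=k+1$, and take $p,q$ multiplicatively independent. Now (13) fails, and further vacua survive. We find one with no magnetic counterpart. Since priming is an involution, we may assume $3\ell F\le N<6\ell F$, and $N>6\ell$ if $F=2$.

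The *class* of a character is its image in $\mathbb Z[\mathbb C^*/\langle p,q\rangle]$. In this quotient $x$ has order $L$. The *size* of $v=[a]+y[b]$ is $a+b=2b+c$.

*Step 1: a vacuum with nonzero weight.* Deform to $y=\varepsilon x^\ell$ and $pq=\varepsilon^2x^L$, keeping (1). By (12), $\Delta_0(v)$ has a finite nonzero limit as $\varepsilon\to1$ in the following cases.

- **(i)** $c=3\ell+1$ and $0\le b\le k$. The sizes are $3\ell+1,3\ell+3,\dots,7\ell+1$. The only singular factors are $\Gamma(\varepsilon)\Gamma(x^L)=\Gamma(\varepsilon)/\Gamma(\varepsilon^2)$, which tends to 2.
- **(ii)** $c=\ell$ and $0\le b\le k$. The sizes are $\ell,\ell+2,\dots,5\ell$. No factor is singular.
- **(iii)** Size 0 or 1. No factor is singular.

We choose $V$ with $v_1$ of kind (i), all $v_f$ of these kinds, and sizes $n_f$ not all equal. Put $N_1=(F-1)(7\ell+1)$.

If $N\le N_1$, use $j$ flavours of kind (i), where $1\le j\le F-1$, and kind (iii) for the rest. This is possible because the intervals $[j(3\ell+1),\,j(7\ell+1)+1]$ cover all integers from $3\ell+1$ to $N_1$.

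If $N>N_1$, put $r=N-N_1$, so that $1\le r\le5\ell-2$. Let $n_F$ be the least integer that is at least $\max(r,3\ell)$ and has the parity of $r$. It is a size of kind (i) or (ii). Take $n_1=7\ell+1-(n_F-r)$, which is a size of kind (i) and exceeds $n_F$. Let all other sizes be $7\ell+1$.

For generic flavours, $\Delta(V)$ has a finite nonzero limit. Put $B_0=\Pi V$ at $\varepsilon=1$.

Suppose that (2) holds. The poles of the $I^-$ part of either side can meet $B_0$ for generic balanced flavours only if all $n_f$ are equal. So (3) gives
$$\frac1{N!}\sum_{\Pi v=B_0}\operatorname{Res}_vW=\frac{\mathcal M}{N'!}\sum_{\Pi v'=\gamma B_0}\operatorname{Res}_{v'}W'.\tag{14}$$
Attach the character $A=\sum v_i$ to an electric point, and $A=MS-\mu\sum1/v_i'$ to a magnetic point. Each $A$ in (14) has product $B_0$, and has $n_f$ terms of flavour $f$, counted with sign.

By (R) and Proposition 4, the part of either side with a given class of $A$ is a limit of terms (7), with $e=0$, belonging to vacua of that class.

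*Step 2: the class of $V$ violates (14).* We have $(1-x)v=1+x^\ell-x^a-x^{b+\ell}$. So the class of $v$ determines the unordered pair $\{a,b+\ell\}$ modulo $L$. The two entries agree exactly when $c\equiv\ell\pmod L$, as they do in kinds (i) and (ii).

For these kinds, any vacuum of the same class has the same $c$ modulo $2L$, since the size fixes the parity of $c$. The values $\ell$ and $3\ell+1$ are the least nonnegative ones in their residue classes modulo $2L$. At fixed size, the exponent of $x$ in $\Pi v$ is $(c-\ell)^2/4$ plus a constant. In kind (iii), the size determines the vacuum.

So every other vacuum in the class of $V$ has product of modulus less than $|B_0|$ and cannot contribute. The electric part of this class is therefore $\lim\Delta(V)\ne0$.

For a magnetic vacuum, $M-\mu (v_1')^{*}=[2k-a_1']+y[k-b_1']$. To have the class of $v_1$, it would need $c_1'\equiv\ell\pmod L$. The size of $v_1'$ would be $6\ell-n_1\le3\ell-1$, which has the parity of $\ell+1$. This forces $c_1'\ge3\ell+1$, which exceeds the size. So the magnetic part of this class is zero.

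*Step 3: other classes cannot compensate.* Vary $t_1=\tau$ and $t_2=C/\tau$, with everything else fixed. The term of (14) with character $A$ is
$$\Psi_A(\tau)=\Gamma[(\tau+C/\tau)A]$$
times a polynomial, with constant coefficients, in functions $\psi_j(c\tau^{\pm1})$. Here $\psi_j=(u\,d/du)^j\log\Gamma$ with $j\ge1$, and the $c$ are constants.

Let $\mathbb F$ be the field of meromorphic functions invariant under $\tau\mapsto p\tau$. Let $\sigma$ be the shift $\tau\mapsto q\tau$, and put $\eta=\tau\theta'(\tau)/\theta(\tau)$. Then
$$(\sigma-1)\eta\in\mathbb F,\qquad (\sigma-1)\psi_j(c\tau^{\pm1})\in\mathbb C\eta+\mathbb F.$$
Moreover, $\sigma$ multiplies $\Psi_A/\Psi_V$ by
$$e_A=\theta[(\tau-C/q\tau)(A-V)]\in\mathbb F.$$

After division by $\Psi_V$, each term therefore lies in a finite-dimensional $\sigma$-stable $\mathbb F$-space. Filter this space by degree, with $\deg\eta=1$ and $\deg\psi_j=2$. All its composition factors are one-dimensional with multiplier $e_A$.

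Two such factors are isomorphic only if $e_A/e_{\tilde A}=\sigma\phi/\phi$ for some $\phi\in\mathbb F$. Comparing divisors modulo $\langle p,q\rangle$, this forces $A^*-CA$ and $\tilde A^*-C\tilde A$ to have the same class. By the Jordan–Hölder theorem, (14) holds separately for each class of $A^*-CA$.

If $F\ge3$, then $C$ is a free parameter, so this class determines the class of $A$. That contradicts Step 2.

If $F=2$, then $C=(pq)^2x^{-N}/(s_1s_2)$. For an electric or magnetic vacuum, write $A=\sum_fs_f([a_f]+y[b_f])$ with integers $a_f,b_f$. Consider the pairs, modulo $L$,
$$\pi_1=\{a_1,\ b_1+\ell\},\qquad \pi_2=\{N+1-a_2,\ N+1-b_2-\ell\}.$$
The class of $A^*-CA$ determines the multiset $\pi_1\cup\pi_2$, and the sizes determine the sum of each pair.

For $V$, the pair $\pi_1$ has two equal entries. So the only other possible splitting exchanges $\pi_1$ and $\pi_2$, and it requires their sums to be equal. If $N>N_1$, then $\pi_2$ also has two equal entries. Since $L$ is odd, equal sums give $\pi_1=\pi_2$, and the exchange changes nothing. If $N\le N_1$, equal sums mean $N\equiv6\ell\pmod L$. This is impossible because $6\ell<N\le7\ell+1$.

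The pairs and the sizes determine the class of $A$. So again only the class of $V$ contributes to its part of (14), contradicting Step 2. ∎

The $E_7$ identity conjectured in [6] is not addressed here.
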